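\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\p{\partial}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\fm{\mathfrak m}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Res{Res}

\title{Nonlinear damping and stability of discontinuous relaxation shocks in several space dimensions}
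\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that spectral stability implies nonlinear asymptotic stability for planar relaxation shocks containing a subshock, at any amplitude and in any dimension $d\ge2$, when the subshock belongs to an extreme characteristic family and the equilibrium equation is scalar. The main step needs no assumption on the equilibrium system: a linear high-frequency resolvent bound implies a nonlinear damping estimate, whatever the number and type of turning points. The resolvent bound is shown to be equivalent to decay along reflected rays, and to existence of a symmetrizer built from polynomials in the symbol. For discontinuous hydraulic shocks of the two-dimensional Saint-Venant equations, we verify all hypotheses but one throughout the convectively stable range of Froude numbers. The remaining one, absence of unstable eigenvalues, has been checked numerically by Yang and Zumbrun. We prove it for all these shocks in narrow channels, and in the whole plane for an open set of shocks containing every amplitude.
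\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large-time stability, in dimension $d\ge2$, of planar traveling waves of a system of balance laws
\begin{equation}\label{law}
\p_tw+\sum_{j=1}^d\p_{x_j}f_j(w)=r(w),\qquad w\in\R^n,
\end{equation}
whose profile contains a jump. Such jumps, or \emph{subshocks}, typically appear in a relaxation shock once it outruns the fastest characteristic ahead of it. The standard example is the hydraulic shock, or bore, of inclined shallow-water flow.

For smooth profiles there is a well-developed route from spectral to nonlinear stability \cite{MaZ,KwZ,Kw,SrZ}. Linear decay estimates, which lose derivatives, are combined with a \emph{nonlinear damping estimate}
\begin{equation}\label{damp}
\|v(t)\|_{H^s_\alpha}^2\le Ce^{-\theta t}\|v(0)\|_{H^s_\alpha}^2
+C\int_0^te^{-\theta(t-t')}\|v(t')\|_{L^2_\alpha}^2\,dt',
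\end{equation}
which restores them. Here $v$ is the perturbation and $\alpha$ a spatial weight. For discontinuous profiles in one dimension, this route has been followed for hydraulic shocks in \cite{YZ,SYZ,FRYZ} and for piecewise constant waves in \cite{FR}; general one-dimensional damping estimates are given in \cite{Ba}. In several dimensions, scalar equations are treated in \cite{DR}. For systems one has the short-time theory of Majda and M\'etivier \cite{M,Met} and the spectral studies \cite{Er,LWZ,YZ2}. We know of no long-time stability theorem for a discontinuous relaxation profile.

Zumbrun \cite{Z} proposed to derive \eqref{damp} from linear high-frequency resolvent bounds by means of Kreiss symmetrizers \cite{K}, and identified turning points as the obstacle. For large-amplitude waves in $d=2$, he constructs symmetrizers when the resolvent equation splits into blocks of size at most two, each with at most one turning point, of Airy type. He deduces the damping estimate for smooth waves and outlines the changes required by a subshock. He names the nonlinear stability of multidimensional discontinuous profiles, extending \cite{YZ,FRYZ}, as the next main open problem, and asks in particular about convective stability of nonmonotone hydraulic shocks.

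\subsection{Main results}
We consider symmetrizable systems of constant multiplicity, and noncharacteristic profiles with one uniformly stable subshock of an extreme family.

Our first result is that the high-frequency resolvent bound, with no further hypothesis, implies \eqref{damp}. Turning points may be of any number and any degeneracy, and may lie on the subshock. The resolvent bound is equivalent to exponential decay of energy along reflected rays, and also to the existence of a symmetrizer. {\bf See Theorem \ref{equiv}.}

Next, we prove that spectral stability implies nonlinear stability. For perturbations that decay exponentially in the normal direction, the shape of the wave converges at the rate $t^{-(d+1)/4}$ and the front spreads like a heat kernel. {\bf See Theorem \ref{weighted}.} For relaxation systems with scalar equilibrium equation and stable endstates, no weight is needed, and the rate is $t^{-d/4}$. {\bf See Theorem \ref{unweighted}.}

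Finally, we treat discontinuous hydraulic shocks, monotone or not. We prove \eqref{damp} for all Froude numbers below the threshold of convective instability found in \cite{YZ2}. Nonlinear stability is thereby reduced to the absence of unstable eigenvalues, which was observed numerically in \cite{YZ2}. We do not prove this absence for all parameters. We prove it in two cases, where stability is therefore unconditional: for every such shock in a narrow channel, and in the whole plane for an open set of shocks containing every amplitude. {\bf See Theorem \ref{sv}.}

Two observations allow us to avoid normal forms at turning points. First, the Friedrichs energy flux multiplied by any real polynomial in the symbol of the resolvent equation is conserved to leading order, for all nearby states at once. Second, positivity of the remaining terms has to be checked only on real characteristics. The construction thus reduces to finding a scalar escape function for a flow in the plane.

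Several ingredients are borrowed. Polynomial multipliers for boundary problems go back to Sakamoto \cite{Sa}, escape functions to \cite{MRS}, and the compensator of Lemma \ref{comp} is a relative of that in \cite{SK}. Ray conditions for decay are familiar from \cite{BLR}. Balances between reflection loss and interior growth occur in Erpenbeck's criterion for detonations \cite{Er,LWZ}, in \cite{YZ2,Z}, and, with gliding rays, in \cite{Gal}. The weighted low-frequency argument follows the pattern of \cite{Kap}.

\section{Damping and high-frequency stability}

\subsection{Assumptions}
Write $x=x_1$, $y=(x_2,\dots,x_d)$, $A_j=df_j$ and $A(w,\xi,\eta)=\xi A_1+\sum\eta_jA_j$. Sums over $j$ without limits run from $2$ to $d$. Let $\bar w(x)$ be a steady weak solution, smooth up to $x=0$ on each side. Coefficients without argument are evaluated at $\bar w(x)$, and $[\,\cdot\,]$ is the value at $0^+$ minus that at $0^-$.

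Fix $\kappa_\pm\ge0$, possibly zero, and put
\[
\alpha(x)=e^{\kappa_\pm|x|}\quad(x\gtrless0),\qquad \|v\|_k=\|v\|_{H^k_\alpha}=\|\alpha v\|_{H^k(\{x\ne0\})}.
\]
Fix an integer $s\ge d+4$. The positive constants $C,c,\theta$ may change from line to line. Let $I=[-\infty,0^-]\cup[0^+,+\infty]$. We call a function \emph{regular} if it is smooth up to $x=0$ on each side and each derivative has a limit as $x\to\pm\infty$, locally uniformly in the other variables. We assume throughout:

\smallskip
\noindent{\bf(A1)} Near the closure of the range of $\bar w$ there is a smooth symmetric $P(w)>0$ with all $PA_j$ symmetric, and the eigenvalues $a_l$ of $A$ have constant multiplicity for $(\xi,\eta)\neq0$.

\smallskip
\noindent{\bf(A2)} $|\p_x^k(\bar w-w_\pm)|\le C_ke^{-\theta|x|}/\alpha(x)$ for $x\gtrless0$ and all $k$. The matrix $A_1$ is invertible on $I$. Counting multiplicity, it has no negative eigenvalue for $x<0$ and exactly one for $x>0$.
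\smallskip

We call $a_l$ a \emph{sheet}, simple or multiple, and denote its eigenprojector by $\Pi_l$. For $\zeta=(\tau,\eta)$, a \emph{root} is a solution $\xi$ of $\det(\tau+A(\bar w(x),\xi,\eta))=0$. If $\Im\tau<0$ and $\eta$ is real, no root is real. Deforming to $\eta=0$ shows that for $x\ge0^+$ exactly one root has $\Im\xi<0$. Let $\ell$ be a left null vector of $\tau+A$ at this root and at $x=0^+$, and set
\[
b(\zeta)=\tau[\bar w]+\sum\eta_j[f_j(\bar w)].
\]
Majda's uniform stability condition for the subshock reads:

\smallskip
\noindent{\bf(A3)} $|\ell\,b(\zeta)|\ge c|\ell||\zeta|$ for $\Im\tau<0$, $\eta\in\R^{d-1}$.

\subsection{Perturbation equations and short-time theory}
For a solution with front $x=\psi(t,y)$, write $w(t,x+\psi,y)=\bar w(x)+v(t,x,y)$. By (A3), the vectors $[\bar w],[f_2],\dots,[f_d]$ are independent. For small $v$, the Rankine--Hugoniot conditions therefore give
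\begin{equation}\label{slave}
\nabla_{t,y}\psi=\mathcal F(v(0^+),v(0^-)),\qquad \mathcal F\text{ smooth},\quad\mathcal F(0)=0.
\end{equation}
The good unknown $u=v-\psi\bar w'$ satisfies
\begin{equation}\label{pert}
\begin{aligned}
\mathcal Lu&:=\p_tu+\p_x(A_1u)+\sum A_j\p_ju-dr(\bar w)u=N&&(x\ne0),\\
\mathcal B(u,\psi)&:=b(\p_t,\p_y)\psi-[r(\bar w)]\psi-[A_1u]=g&&(x=0).
\end{aligned}
\end{equation}
Here $g$ is quadratic in the traces of $v$, and $N=Q_0+\sum_{j=1}^d\p_jQ_j$. The $Q_j$ are regular functions of $x$ and $p:=(v,\nabla_{t,y}\psi)$, of size $O(|p||v|)$, and $Q_0=r(\bar w+v)-r(\bar w)-dr(\bar w)v$. Set
\[
\cA(x,p)=A_1(\bar w+v)-\p_t\psi-\sum\p_j\psi\,A_j(\bar w+v),\qquad
E=\p_xA_1-dr(\bar w)-\frac{\alpha'}{\alpha}A_1,
\]
and consider the linear problem
\begin{equation}\label{lin}
\p_tZ+\cA\,\p_xZ+\sum A_j(\bar w+v)\p_jZ+EZ=\mathsf f,\qquad \mathcal B(Z,\varphi)=\mathsf g .
\end{equation}
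For $p=0$, this is \eqref{pert} written for $Z=\alpha u$.

Data $(v_0,\psi_0)$ are \emph{admissible} if they lie in $H^k_\alpha\times H^k$ for all $k$ and satisfy the compatibility conditions at the front to all orders. An example is $v_0\in C_c^\infty(\{x\neq0\})$, $\psi_0=0$. Smallness will be required of $s$ derivatives only. We use the following known results; see \cite{M}, \cite[\S\S2--4]{Met} and \cite[Ch.~12]{BS}. They are stated there for conservation laws. The source, the weight and the variation of $\bar w$ contribute only lower-order terms, which do not affect the proofs.

\begin{proposition}\label{short}
\emph{(i)} If $\|p\|_{W^{1,\infty}}$ is small, then \eqref{lin} is well posed, and on $[0,T]$
\[
\sup_t\|Z(t)\|_{L^2}+|Z(0^\pm)|_{L^2}+|\varphi|_{H^1}\le
Ce^{CT}\big(\|Z|_{t=0}\|_{L^2}+|\varphi|_{t=0}|_{H^{1/2}}+\|\mathsf f\|_{L^2}+|\mathsf g|_{L^2}\big).
\]
\emph{(ii)} Admissible data with $\|v_0\|_s$ small generate a unique solution, with values in $H^k_\alpha\times H^k$ for all $k$. It continues as long as $\|v\|_s$ remains small.
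\end{proposition}

For a solution on $[0,T]$, let $\cT_k$ be the sum of the space-time $H^k$ norms of $\alpha v$ and of $v(0^\pm)$.

\begin{lemma}\label{diff}
Suppose $\sup_{[0,T]}\|v\|_s\le\eps\le\eps_T$, and let $\p^\beta=\p_{t,y}^\beta$, $1\le|\beta|\le s$. Then $Z_\beta=\alpha\p^\beta u$ and $\varphi=\p^\beta\psi$ solve \eqref{lin} with $\|\mathsf f\|_{L^2}+|\mathsf g|_{L^2}\le C\eps\cT_s$. Moreover,
\begin{equation}\label{local}
\sup_{[0,T]}\|v\|_s+\cT_s\le C_T\|v(0)\|_s .
\end{equation}
\end{lemma}

\begin{proof}
The equation, \eqref{slave} and the trace theorem give $\|\p_t^kv\|_{s-k}\le C\|v\|_s$ by induction on $k$. Apply $\p^\beta$ to \eqref{pert}, and move the terms with $|\beta|+1$ derivatives of $v$ to the left. What remains is a sum of products of at least two derivatives of $p$, at least one of them a derivative of $v$. Each factor has order between $0$ and $s$, and the total order is at most $s+1$.

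All factors but the highest are $O(\eps)$ in $L^\infty$, and those involving $v$ are also $O(\eps)$ in $L^\infty_{t,y}L^2_\alpha$. The highest is bounded by $C\cT_s$ in $L^2_\alpha$ if it involves $v$, and in $L^2_{t,y}$, by \eqref{slave}, if it involves $\psi$. The substitution $\p^\beta v=\alpha^{-1}Z_\beta+\varphi\bar w'$ adds terms $O(\eps)(|Z_\beta|+e^{-\theta|x|}|(\varphi,\nabla\varphi)|)$. This bounds $\mathsf f$, and $\mathsf g$ is similar.

By \eqref{slave}, $|\varphi(0)|_{H^{1/2}}\le C\|v(0)\|_s$, so Proposition \ref{short}(i) controls the tangential derivatives. We recover $v$ by integration in time, and normal derivatives from the equation, since $\cA$ is invertible. Absorbing $C_T\eps\cT_s$ gives \eqref{local}.
\end{proof}

Let $\mathcal L_{\lambda,\eta}$ and $\mathcal B_{\lambda,\eta}$ be obtained by replacing $(\p_t,\p_y)$ with $(\lambda,i\eta)$. \emph{High-frequency stability} means that for all $(u,\psi)\in H^1_\alpha\times\C$,
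\begin{equation}\tag{HF}\label{HF}
\|u\|_0\le C\big(\|\mathcal L_{\lambda,\eta}u\|_0+|\mathcal B_{\lambda,\eta}(u,\psi)|\big)
\quad\text{when }\Re\lambda\ge0,\ |\lambda|+|\eta|\ge C .
\end{equation}

\subsection{Rays and their reflection}
From now on $\zeta\ne0$ is real. A real root $\xi$ solves $\tau+a_l=0$ for exactly one $l$. It is \emph{outgoing}, \emph{incoming} or \emph{glancing} according as $\p_\xi a_l$ is positive, negative or zero. Its \emph{order} is the order of vanishing of $\tau+a_l$ in $\xi$.

\begin{lemma}\label{roots}
For $x\in[0^+,+\infty]$, all roots are real and outgoing, apart from exactly one of the following:
\begin{enumerate}
\item[(a)] a conjugate pair of simple nonreal roots;
\item[(b)] an incoming root on a simple sheet;
\item[(c)] a glancing root on a simple sheet, either of order $2$, or of order $3$ with $\p_\xi^3a_l>0$.
\end{enumerate}
At $x=0^+$, a left null vector $\ell$ at an exceptional root satisfies $\ell\,b\ne0$.
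\end{lemma}

\begin{proof}
Replace $\tau$ by $\tau-i\eps$. A real root $\xi_0$ of order $k$ splits according to $c_0(\xi-\xi_0)^k\approx i\eps$, with $c_0\neq0$ real. Of these $k$ roots, $k/2$ lie in the lower half-plane if $k$ is even, and $(k-\operatorname{sgn}c_0)/2$ if $k$ is odd. Each is counted with the multiplicity of the sheet. A nonreal pair contributes its multiplicity. The total is one, which leaves only the cases listed. The last assertion is the limit of (A3).
\end{proof}

Put $J=PA_1$ and $\cG=-A_1^{-1}(\tau+\sum\eta_jA_j)$, so that $\tau+A=A_1(\xi-\cG)$. Both $J$ and $J\cG$ are symmetric. To leading order, the boundary condition with $u(0^-)=0$ requires $u(0^+)$ to be a multiple of $u_*=A_1(0^+)^{-1}b$. At $x=0^+$, define
\begin{equation}\label{m}
\fm(\xi)=u_*^TJ(\xi-\cG)^{-1}u_*=\sum_l\frac{\la P\Pi_lb,\Pi_lb\ra}{\tau+a_l},
\end{equation}
the second expression holding for real $\xi$. For a polynomial $q$,
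\begin{equation}\label{B}
B(q):=u_*^TJq(\cG)u_*=\sum_{\rm roots}\Res(q\,\fm).
\end{equation}
If all roots are real, the right side makes sense for smooth $q$.

By Lemma \ref{roots}, an exceptional real root of order $k$ is a pole of $\fm$ of order exactly $k$. At a nonreal root with eigenvector $e$, the residue is $(e^TPb)^2/e^TJe\ne0$. In case (b), the residues are the energy fluxes of the modes composing $u_*$. The \emph{reflection coefficient} from the incoming root $\xi_-$ to an outgoing root $\xi_+$ is therefore
\[
R=\Res_{\xi_+}\fm\,\big/\,|\Res_{\xi_-}\fm| .
\]

A \emph{ray} on a simple sheet $a(x,\xi)=a_l(\bar w(x),\xi,\eta)$ is a solution of $\dot x=a_\xi$, $\dot\xi=-a_x$, $\tau+a=0$ in $x>0$. By the Friedrichs energy identity, the energy it carries grows at the rate
\[
\gamma=\la(\p_xJ-2\Re PE)e,e\ra,\qquad e\in\operatorname{range}\Pi_l,\quad\la Pe,e\ra=1 .
\]
A \emph{broken ray} is a finite succession of rays with the same $\zeta$. Each but the last ends at the incoming root at $x=0$, and the next starts from an outgoing root there. Its \emph{gain} is $\exp(\int\gamma\,dt)$ times the product of its reflection coefficients. The \emph{ray condition} (R) consists of:

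\smallskip
\noindent{\bf(R1)} At $x=\pm\infty$, for all $l$ and $(\xi,\eta)\ne0$, the eigenvalues of $\Pi_lE\Pi_l$ on $\operatorname{range}\Pi_l$ have positive real part.

\smallskip
\noindent{\bf(R2)} Every broken ray of duration $T$ has gain at most $Ce^{-\theta T}$.

\subsection{The equivalence theorem}
For small $p$, regarded as a parameter, set
\[
J(x,p)=P(\bar w+v)\cA,\qquad \cG(x,p,\zeta)=-\cA^{-1}\Big(\tau+\sum\eta_jA_j(\bar w+v)\Big).
\]
Again $J$ and $J\cG$ are symmetric. A \emph{characteristic vector} is an eigenvector of $\cG(x,0,\zeta)$ with real eigenvalue.

\begin{definition}
A \emph{symmetrizer} is a regular Hermitian matrix $S(x,p,\zeta)$, homogeneous of degree zero in $\zeta$, with the following properties.
\begin{enumerate}
\item[(S1)] $S\cG$ is Hermitian for all small $p$.
\item[(S2)] At $p=0$ and for all $x\in I$, the forms $\cD=\p_xS-2\Re(SA_1^{-1}E)$ and $\cN=-2\Re(SA_1^{-1})$ are positive on every characteristic vector.
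\item[(S3)] At $p=0$, $[\la Su,u\ra]>0$ whenever $(u(0^+),u(0^-))\ne0$ and $[A_1u]\in\C b(\zeta)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{equiv}
Assume \emph{(A1)--(A3)}, with $d\ge2$. Then \eqref{HF}, the ray condition \emph{(R)}, and existence of a symmetrizer are equivalent. When they hold, there are $\eps,\theta,C>0$ such that every solution with admissible data satisfies \eqref{damp} for as long as $\|v\|_s\le\eps$. The same is true for solutions periodic in $y$.
\end{theorem}

The proof occupies the next two sections.

\section{Nonlinear damping: the method of symmetrizers}

In this section we assume that a symmetrizer exists, and deduce \eqref{HF} and \eqref{damp}.

\subsection{Compensators and linear bounds}

\begin{lemma}\label{comp}
Let $\cH(x,\zeta)$ be continuous and Hermitian on $I\times\{|\zeta|=1\}$, and positive on characteristic vectors. Then there is a regular Hermitian $K(x,\zeta)$ with $\cH+2\Re(iK\cG)\ge c$.
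\end{lemma}

\begin{proof}
By a partition of unity, it suffices to find $K$ at one point. Suppose there is none. Separating the affine space of matrices $\cH+2\Re(iK\cG)$ from the positive definite cone, we find $\varrho\ge0$, $\varrho\ne0$, with $\operatorname{tr}(\varrho\cH)\le0$ and $\cG\varrho=\varrho\cG^*$. Thus $\cG$ preserves the range of $\varrho$, and is self-adjoint there for the inner product $\la\varrho^{-1}\cdot,\cdot\ra$. An orthonormal eigenbasis $(e_i)$ consists of characteristic vectors, and $\varrho=\sum_ie_ie_i^*$. Hence $\operatorname{tr}(\varrho\cH)>0$, a contradiction.
\end{proof}

By compactness, (S3) implies
\begin{equation}\label{bdry}
[\la Su,u\ra]\ge c|u(0^\pm)|^2-C\operatorname{dist}([A_1u],\C b)^2 .
\end{equation}

\begin{proposition}\label{strong}
For $\Re\lambda\ge-\theta$ and $|\lambda|+|\eta|$ large,
\[
\|u\|_0+|u(0^\pm)|+(|\lambda|+|\eta|)|\psi|\le C\big(\|\mathcal L_{\lambda,\eta}u\|_0+|\mathcal B_{\lambda,\eta}(u,\psi)|\big).
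\]
In particular, \eqref{HF} holds.
\end{proposition}

\begin{proof}
Write $\lambda=\mu+i\tau$. For $\mu\ge\mu_0\gg1$ this is Majda's estimate. For $-\theta\le\mu\le\mu_0$, take $K_\cD$ and $K_\cN$ from Lemma \ref{comp}, and put $\tilde S=S+(K_\cD+\max(\mu,0)K_\cN)/|\zeta|$. Integrate $\p_x\la\tilde SZ,Z\ra$ over $x\ne0$, where $Z=\alpha u$. The term of order $|\zeta|$ vanishes by (S1), and the interior form is at least $c-C\theta-C/|\zeta|$.

The boundary condition reads $[A_1u]=(ib+O(1))\psi-\mathsf g$. It gives $|\zeta||\psi|\le C(|u(0^\pm)|+|\mathsf g|)$, and bounds the distance in \eqref{bdry} by $C(|\mathsf g|+|u(0^\pm)|/|\zeta|)$. Young's inequality completes the proof.
\end{proof}

\subsection{An estimate on a fixed time interval}

\begin{proposition}\label{window}
In the setting of Lemma \ref{diff}, let $T\ge3$, $|\beta|=s$ and $Z=Z_\beta$. Then
\[
\int_1^{T-1}\|Z\|_{L^2}^2\,dt\le C\int_0^1\|Z\|^2_{L^2}\,dt+C_T\cR,\qquad \cR:=\cT_s(\eps\cT_s+\cT_{s-1}),
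\]
with $C$ independent of $T$.
\end{proposition}

\begin{proof}
Constants in $O(\cdot)$ may depend on $T$. Choose $\chi\in C_c^\infty(0,T)$, equal to $1$ on $[1,T-1]$, with $\chi\chi'=\chi_1^2-\chi_2^2$. Here $\chi_1\in C_c^\infty(0,1)$ is independent of $T$, and $\chi_2\in C_c^\infty(T-1,T)$. Cutting off $p$ outside $\operatorname{supp}\chi$, we may regard the equations for $\chi Z$ and $\chi_iZ$ as posed for all $t\in\R$. Let $D=-i\nabla_{t,y}$ and $\la D\ra=(1+|D|^2)^{1/2}$. Since $Z$ is a tangential derivative of some $Z_{\beta'}$, any $\tilde\chi\in C_c^\infty(0,T)$ satisfies
\begin{equation}\label{low}
\|\la D\ra^{-1}\tilde\chi Z\|_{L^2}+|\la D\ra^{-1}\tilde\chi Z(0^\pm)|_{L^2}+|\varphi|_{L^2}=O(\cT_{s-1}).
\end{equation}
If $Y(\zeta)$ is smooth and homogeneous of degree zero, then $|Y(\zeta)-Y(\zeta')||\zeta'|\le C\|Y\|_{C^1}|\zeta-\zeta'|$. Hence
\begin{equation}\label{commut}
\|[Y(D),\phi]\nabla_{t,y}\|_{L^2\to L^2}\le C\|Y\|_{C^1}\int|\widehat{\nabla\phi}| .
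\end{equation}
The right side is finite for a time cutoff $\phi$. It is $O(\eps)$, uniformly in $x$, when $\phi$ is a regular function of $(x,p)$, because $p(\cdot,x,\cdot)$ is $O(\eps)$ in $H^{s-1}$.

\emph{The flux identity.} Expand $S=\sum_kS_k(x,p)Y_k(\zeta)$ in real spherical harmonics, a rapidly convergent series, and set $\mathbf S=\sum_kS_kY_k(D)$. The function $V=\chi Z$ satisfies
\[
\p_xV=i\cG(x,p,D)V+\cA^{-1}(-EV+\chi'Z+\chi\mathsf f).
\]
Integrate $\p_x\Re(\mathbf SV,V)_{L^2_{t,y}}$ over $x\ne0$. Use \eqref{commut} in the term $(\mathbf S\,i\cG V,V)$, and integrate by parts in $(\mathbf SV,i\cG V)$. Up to $O(\eps\cT_s^2)$, their sum is the quadratic form of the operator with symbol $i(S\cG-\cG^*S)$, which is zero by (S1). In all other terms we may set $p=0$, at the cost $O(\eps\cT_s^2)$. Commuting cutoffs with multipliers costs $O(\cR)$, by \eqref{low} and \eqref{commut}. We obtain
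\begin{equation}\label{flux}
[(S(D)V,V)]+(\cD(D)V,V)+(\cN(D)\chi_2Z,\chi_2Z)=(\cN(D)\chi_1Z,\chi_1Z)+O(\cR).
\end{equation}
Now $[A_1V]$ differs from $ib(D)\chi\varphi$ by $O(|\varphi|+|\mathsf g|)$. By \eqref{bdry} and Plancherel's theorem, the first term is therefore at least $-C_T\cR$.

\emph{The compensator identity.} Let $(\cH,V)$ be either $(\cD,\chi Z)$ or $(\cN,\chi_2Z)$, and take $K$ from Lemma \ref{comp}. Integrate $\p_x(K(x,D)\la D\ra^{-1}V,V)$ over $x\neq0$. The operator $\la D\ra^{-1}(\cG(x,p,D)-\cG(x,0,D))$ has norm $O(\eps)$ on $L^2$. By \eqref{low}, all terms but the principal one are $O(\cR)$. Thus
\[
2\Re\big(iK(x,D)\cG(x,0,D/|D|)V,V\big)=O(\cR),
\]
and so $(\cH(D)V,V)\ge c\|V\|^2_{L^2}-C_T\cR$. Inserting this in \eqref{flux} gives the result.
\end{proof}

\subsection{Proof of the damping estimate}
Sum Proposition \ref{window} over $|\beta|=s$, and recover normal derivatives from the equation. Use \eqref{local} on $[0,1]$ and on $[0,T]$, together with the interpolation inequality $\cT_{s-1}\le\delta\cT_s+C_{T,\delta}\|\alpha v\|_{L^2}$. This gives
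\[
\int_1^{T-1}\|v\|_s^2\,dt\le\big(C_1+C_T(\eps+\delta)\big)\|v(0)\|_s^2+C_{T,\delta}\int_0^T\|v\|_0^2\,dt,
\]
with $C_1\ge1$ independent of $T$. Fix $T=2+4C_1$, and then $\eps,\delta$ with $C_T(\eps+\delta)\le C_1$. The estimate applies from any starting time $t_k$, and yields $t_{k+1}\in[t_k+1,t_k+T]$ with
\[
\|v(t_{k+1})\|_s^2\le\tfrac12\|v(t_k)\|_s^2+C\int_{t_k}^{t_k+T}\|v\|_0^2\,dt .
\]
Given $t$, iterate from $t_0=0$ until $t_k+T>t$, and use \eqref{local} on $[t_k,t]$. Each time belongs to at most $T+1$ of the intervals used. This proves \eqref{damp} with $\theta=(\log2)/T$. Nothing changes if $y$ is periodic. \qed

\section{Turning points, glancing, and construction of symmetrizers}

\subsection{Glancing at the subshock}
Condition (R2) involves only transversal reflections. We first extract what it implies at glancing. Let $\rho_0=(0,\xi_0)$ be a glancing root of order $k$, and write $\fm=\sum_{i=1}^km_i(\xi-\xi_0)^{-i}+O(1)$. By \eqref{m}, $m_k$ has the sign of $\p_\xi^ka$.

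\begin{lemma}\label{glide}
Assume \emph{(R2)}. If $k=2$ and $a_xa_{\xi\xi}\ge0$ at $\rho_0$, then $\gamma+a_xm_1/m_2<0$ there. If $k=3$ and $a_x=0$ at $\rho_0$, then $\gamma<0$ there.
\end{lemma}

\begin{proof}
Let $k=2$. Move $\tau$ slightly, so that $\xi_0$ splits into an incoming root $\xi_-$ and an outgoing root $\xi_+$. As the displacement tends to zero, contour integrals of $\fm$ and $(\xi-\xi_+)\fm$ give
\[
\Res_{\xi_+}\fm+\Res_{\xi_-}\fm\to m_1,\qquad(\xi_--\xi_+)\Res_{\xi_-}\fm\to m_2 .
\]
Hence $\log R=(m_1/m_2+o(1))(\xi_+-\xi_-)$.

Fix $T$, and consider the broken ray that starts from $(0,\xi_+)$ and is always reflected into $\xi_+$. It stays within $o(1)$ of $\rho_0$ on $[0,T]$. Indeed, if $a_xa_{\xi\xi}>0$, it repeats a short arc from $\xi_+$ to $\xi_-$. If $a_x=0$, each piece starts within $o(1)$ of the rest point $\rho_0$. If it has $N$ reflections, the total change of $\xi$ shows that $N(\xi_+-\xi_-)=Ta_x(\rho_0)+o(1)$. Its gain therefore tends to $\exp T(\gamma+a_xm_1/m_2)$. Apply (R2) and let $T\to\infty$.

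If $k=3$, then $a_\xi(0,\xi)\ge0$ near $\xi_0$, so $\dot x\ge-Cx$ near $\rho_0$. Rays starting in $x>0$ close to the rest point $\rho_0$ thus remain in $x>0$ and close to $\rho_0$ on $[0,T]$. We conclude in the same way.
\end{proof}

\subsection{From rays to symmetrizers}

\begin{proposition}\label{construct}
Condition \emph{(R)} implies the existence of a symmetrizer.
\end{proposition}

\begin{proof}
Conditions (S1)--(S3) are convex in $S$, and (S2)--(S3) are open. By a partition of unity on the sphere, it suffices to fix $\zeta$ and find $S$ satisfying (S1) near $\zeta$ and (S2)--(S3) at $\zeta$.

\emph{Step 1: sheets without turning points.} We have $\p_\xi a_l>0$ on every sheet for $x<0$, because $J>0$ there. By Lemma \ref{roots}, the same holds on multiple sheets for $x>0$. Each such sheet carries one root $\xi_l(x,p,\zeta)$. It is a real semisimple eigenvalue of $\cG$, with regular left and right eigenblocks $L_l$, $R_l$ satisfying $L_lR_l=\mathrm{Id}$.

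At $p=0$, the rows of $L_lA_1^{-1}$ annihilate $\tau+A$, and $\Pi_lA_1\Pi_l=\p_\xi a_l\,\Pi_l$. Hence $L_lA_1^{-1}R_l=1/\p_\xi a_l$. For the same reason, $M_l=(\p_xL_l-L_lA_1^{-1}E)R_l$ converges exponentially at infinity to a matrix similar to $-\Pi_lE\Pi_l/\p_\xi a_l$. By (R1), there is $Q_\infty>0$ with $\Re(Q_\infty M_l)<0$ at infinity. Set
\[
S_l=-L_l^*Q(x)L_l,\qquad Q(x)=Q_\infty\exp\Big(-N\int_0^xe^{-\theta|x'|}dx'\Big).
\]
Then $S_l$ satisfies (S1). On the range of $R_l$, its forms $\cD$ and $\cN$ are $-Q'-2\Re(QM_l)$ and $2Q/\p_\xi a_l$. Both are positive for large $N$. They vanish on all other characteristic vectors.

\emph{Step 2: polynomial fluxes.} Let $x>0$, and let $q(x,\xi)$ be a real polynomial in $\xi$ with regular coefficients. Since $J\cG=\cG^TJ$, the matrix
\[
S_q=-J(x,p)\,q\big(x,\cG(x,p,\zeta)\big)
\]
is symmetric and satisfies (S1). Let $\cG e=\xi e$ with $\xi$ real and $\la Pe,e\ra=1$. Then $\la Je,e\ra=a_\xi$. Differentiating $A_1\cG=-\tau-\sum\eta_jA_j$ gives $\la J(\p_x\cG)e,e\ra=-a_x$. Also $\la J\p_x(\cG^k)e,e\ra=k\xi^{k-1}\la J(\p_x\cG)e,e\ra$. The forms of $S_q$ are therefore
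\begin{equation}\label{key}
\la\cD e,e\ra=-(X+\gamma)q,\qquad\la\cN e,e\ra=2q,\qquad X:=a_\xi\p_x-a_x\p_\xi .
\end{equation}
On a multiple sheet, $\gamma$ depends on $e$. The computation holds at turning points of any kind.

\emph{Step 3: an interior escape function.} Let $\Sigma\subset[0,+\infty]\times\R$ be the compact set of real roots on simple sheets. Distinct sheets give disjoint parts of $\Sigma$, so $a$ and $\gamma$ are single-valued near it. Extend them to regular functions on the plane, smooth across $x=0$ and vanishing for $x\le-1$ and for large $|\xi|$. Let $\Phi_t$ be the flow of $X$.

We claim that $\exp\int_0^T\gamma\le Ce^{-\theta T}$ on all trajectories contained in $\Sigma$. At $x=\infty$ this is (R1). Elsewhere it is (R2), unless the trajectory touches $x=0$ at an intermediate time, necessarily at the glancing point $\rho_0$. If it does so once, split it in two. If $\rho_0$ is a rest point, use Lemma \ref{glide}. Otherwise the trajectory is periodic. The neighboring level curves inside it are then closed rays in $x>0$, for nearby $\tau$. On them the mean of $\gamma$ is at most $-\theta$, and this passes to the limit. The claim is proved.

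Fix $T$ with $Ce^{-\theta T}<\frac12$. Let $\sigma(x)$ be smooth and bounded, positive for $x<0$ and zero for $x\ge0$. Put $G_t=\exp\int_0^t(\gamma-N\sigma)\circ\Phi_{t'}\,dt'$. At each point of $\Sigma$ we have $G_T<\frac12$ for large $N$, whether or not the trajectory enters $x<0$. By monotonicity and compactness, one $N$ serves for all of $\Sigma$. The regular function $q_0=\int_0^TG_t\,dt$ then satisfies
\[
q_0>0,\qquad(X+\gamma)q_0=G_T-1<-\tfrac12\qquad\text{on }\Sigma .
\]
We cut off $q_0$, and the functions below, so that they vanish near the roots on multiple sheets.

\emph{Step 4: the boundary inequality.} In cases (b) and (c) of Lemma \ref{roots} at $x=0^+$, we now find a regular $q$ with
\begin{equation}\label{goal}
q>0\ \text{ and }\ (X+\gamma)q<0\ \text{ on }\Sigma,\qquad B(q)<0 .
\end{equation}

\emph{An incoming root $\xi_-$.} Follow the trajectory $\rho(t)$, $t\le0$, backward from $(0,\xi_-)$. On it put $q_1(\rho(t))=\exp\int_t^0\gamma$, so that $(X+\gamma)q_1=0$. Since $X\ne0$ on the trajectory, $\Sigma$ coincides with it near any compact arc of it.

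Suppose it returns to $x=0$, at an outgoing root $\xi_+$. It is then a component of $\Sigma$, and we extend $q_1$ smoothly, by zero on the other components. Condition (R2), applied to repetitions of this loop, gives $Rq_1(0,\xi_+)<1$. Hence
\[
B(q_1)=|\Res_{\xi_-}\fm|\,\big(Rq_1(0,\xi_+)-1\big)<0 .
\]
If it does not return, then $q_1(\rho(t))\to0$ as $t\to-\infty$, by (R2). Cut off $q_1$ over $-L-1\le t\le-L$, and extend it by zero on the rest of $\Sigma$. Then $B(q_1)=\Res_{\xi_-}\fm<0$, while $(X+\gamma)q_1\to0$ on $\Sigma$ as $L\to\infty$. In either case take $q=q_0+Nq_1$, with $N$ large and then $L$ large.

\emph{Glancing of order two, with $a_xa_{\xi\xi}>0$.} The point $\rho_0$ is isolated in $\Sigma$. Let
\[
q_1=1-(m_1+\delta)(\xi-\xi_0)/m_2
\]
near it, and $q_1=0$ near the rest of $\Sigma$. Then $B(q_1)=-\delta$. For small $\delta>0$, Lemma \ref{glide} gives $(X+\gamma)q_1<0$ at $\rho_0$. Take $q=q_0+Nq_1$.

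\emph{Glancing of order two, with $a_xa_{\xi\xi}\le0$.} Fix $N>|B(q_0)|$. Let $0\le\chi\le1$ equal $1$ near $\rho_0$ and be supported where $Na_x/m_2<\frac14$. Choose $\phi(\xi)$ with $0\le-m_2\phi'\le N$, with $m_2\phi'(\xi_0)=-N$, and with $\sup|\phi|$ arbitrarily small. Then
\[
(X+\gamma)(\chi\phi)\le\tfrac14+O(\sup|\phi|),\qquad B(\chi\phi)=-N+O(\sup|\phi|).
\]
Take $q=q_0+\chi\phi$.

\emph{Glancing of order three.} Take $q=q_0+\chi\phi$, where $\chi$ is a cutoff at $\rho_0$, $\phi$ is small in $C^1$, and $m_3\phi''(\xi_0)=-2N$ with $N>|B(q_0)|$.

\emph{Step 5: assembly.} Let $C_0=-\sum_l\la S_l(0^+)u_*,u_*\ra$, summed over multiple sheets. In cases (b) and (c), scale $q$ so that $B(q)<-C_0$. Replace it by a Bernstein polynomial in $\xi$, on an interval containing all real roots. These polynomials have regular coefficients and converge with two derivatives, uniformly in $x$. The inequalities therefore persist, and $q$ is as small as we wish in $C^1$ on the multiple sheets.

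In case (a), approximate $q_0$ in the same way. By Runge's theorem, there is a real polynomial that is arbitrarily small in $C^1$ on the interval and arbitrarily close to a prescribed value at a nonreal root. The residue of $\fm$ there is nonzero, so adding such a polynomial achieves $B(q)<-C_0$.

For $x>0$, let $S=S_q+\sum_lS_l$, summed over multiple sheets. By \eqref{key} it satisfies (S2), and by \eqref{B} it satisfies (S3) when $u(0^-)=0$. For $x<0$, let $S=N\sum_lS_l$, summed over all sheets. This matrix is negative definite, so (S3) holds in full for large $N$.
\end{proof}

\subsection{Necessity of the ray condition}

\begin{proposition}
Condition \eqref{HF} implies \emph{(R)}.
\end{proposition}

\begin{proof}
It suffices to bound broken rays that start in $x>0$ and have $\eta\ne0$ and no glancing root at $0^+$, since all others are limits of these. Indeed, if there is a reflection, we are in the open case (b). If there is none, we can vary $\tau$ by moving the initial $\xi$, and glancing values of $\tau$ form a null set by Sard's theorem.

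Follow such a ray together with all its reflected descendants, including those on multiple sheets. There are finitely many in any bounded time. The Gaussian beam construction \cite{Ra} attaches to each a wave packet
\[
h^{-1/4}e^{i(\Phi(t,x)+\eta\cdot y)/h}(e_0+he_1),\qquad\Im\Phi\ge c|x-x(t)|^2 .
\]
It solves the interior equation in \eqref{lin}, with $p=0$, up to $o(1)$ in $L^2_{t,x}$ as $h\to0$. At a reflection all roots are real and transversal. We give the outgoing packets the phase of the incoming one on $x=0$, and amplitudes that make the total trace a multiple of $u_*$ to leading order. A front $\varphi_h=O(h)$ in $L^2_t$ then satisfies the boundary condition up to $o(1)$.

Let $Z_h$ be the sum of the packets, extended by zero to $x<0$. Away from reflection times, distinct packets occupy distinct points of phase space. So $\int\la PZ_h,Z_h\ra dx$ converges boundedly to the sum $\cE(t)$ of their energies. Normalize $\cE(0)=1$. Then $\cE(T)$ bounds the gain at time $T$. Proposition \ref{short}(i), at the frequency $\eta/h$, gives
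\begin{equation}\label{apriori}
\cE(t)\le Ce^{C(t-t')}\cE(t'),\qquad t\ge t'.
\end{equation}

Apply \eqref{HF} and Plancherel's theorem to $\chi(t)(Z_h,\varphi_h)$, and let $h\to0$. For all $\mu\ge0$ and $\chi\in C_c^\infty(0,\infty)$, we get
\[
\int\chi^2e^{-2\mu t}\cE\,dt\le C_2\int\chi'^2e^{-2\mu t}\cE\,dt .
\]
The constants do not depend on the ray. Fix $\delta>0$ with $C_2\delta^2\le\frac12$. If $e^{-2\mu t}\cE$ is integrable, we may take $\chi=\min(t,1)e^{\delta\min(t,N)}$. Absorbing and letting $N\to\infty$ gives
\[
\int_1^\infty e^{-2(\mu-\delta)t}\cE\,dt\le C\int_0^1\cE\,dt\le C .
\]
Integrability holds for large $\mu$ by \eqref{apriori}, so after finitely many steps we reach $\mu=0$. With \eqref{apriori}, this yields $\cE(t)\le Ce^{-2\delta t}$, which proves (R2).

For (R1), let $\beta$ be an eigenvalue of $\Pi_lE\Pi_l$ at $\pm\infty$, with $\eta\neq0$. Use a single packet polarized along its eigenvector and centered at $x=\pm1/h$. Then $\cE=e^{-2t\Re\beta}$, so $\Re\beta\ge\delta$. The case $\eta=0$ follows by continuity.
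\end{proof}

This completes the proof of Theorem \ref{equiv}.

\section{Nonlinear iteration}

\subsection{Linear bounds}
After Fourier transform in $y$, the problem $\mathcal Lu=0$, $\mathcal B(u,\psi)=0$ defines a semigroup $e^{tL_\eta}$ on $L^2_\alpha(\R)\times\C$. Its generator has $\lambda$ in its resolvent set exactly when
\[
(\mathcal L_{\lambda,\eta},\mathcal B_{\lambda,\eta}):H^1_\alpha\times\C\to L^2_\alpha\times\C^n
\]
is invertible. The resolvent is thus jointly analytic in $(\lambda,\eta)$. Translation invariance gives $(-\bar w',1)\in\ker L_0$. \emph{Spectral stability} means \eqref{HF} together with:

\smallskip
\noindent{\bf(D1)} For real $\eta$, $L_\eta$ has no spectrum in $\Re\lambda\ge0$, except that $0$ is an isolated, algebraically simple eigenvalue of $L_0$.

\smallskip
\noindent{\bf(D2)} Its continuation satisfies $\Re\lambda_*(\eta)\le-\theta|\eta|^2$ for small $\eta$.

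\begin{lemma}\label{semigroup}
Assume spectral stability and fix $\eta_0$. For $|\eta|\le\eta_0$ and data of norm one, $(u,\psi)=e^{tL_\eta}(u_0,\psi_0)$ satisfies
\[
|\psi|\le Ce^{-\theta|\eta|^2t},\qquad\|u+\psi\bar w'\|_0\le C\big(|\eta|e^{-\theta|\eta|^2t}+e^{-\theta t}\big).
\]
\end{lemma}

\begin{proof}
For $|\eta|\le\delta$, let $\cP_\eta$ be the spectral projector of $\lambda_*(\eta)$. Otherwise let $\cP_\eta=0$. By Proposition \ref{strong}, (D1) and compactness, the resolvent on $\ker\cP_\eta$ is bounded in a half-plane $\Re\lambda\ge-\theta$, uniformly for $|\eta|\le\eta_0$. The constants in the Gearhart--Pr\"uss theorem depend only on this bound and on the a priori growth bound \cite{Pr,HS}. Hence
\begin{equation}\label{decomp}
e^{tL_\eta}=e^{t\lambda_*(\eta)}\cP_\eta+O(e^{-\theta t}).
\end{equation}
Finally, $u+\psi\bar w'$ vanishes on the range of $\cP_0$, and $\cP_\eta-\cP_0=O(|\eta|)$.
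\end{proof}

\subsection{Exponentially localized perturbations}

\begin{theorem}\label{weighted}
Let $d\ge2$, and assume \emph{(A1)--(A3)} and spectral stability. For admissible data with
$E_0=\|v_0\|_s+\|\alpha v_0\|_{L^1_yL^2_x}+\|\psi_0\|_{L^1}$
small, the solution exists globally, with a single smooth front, and
\[
\|v(t)\|_{H^s_\alpha}+\|\nabla_{t,y}\psi(t)\|_{H^{s-1}}\le CE_0(1+t)^{-\frac{d+1}4},\qquad
\|\psi(t)\|_{L^2}\le CE_0(1+t)^{-\frac{d-1}4}.
\]
Moreover, $\|\psi(t)-M\mathcal K(t)\|_{L^2}=o(t^{-(d-1)/4})$ for a constant $M$, where $\hat{\mathcal K}=e^{t\lambda_2(\eta)}$ and $\lambda_2$ is the quadratic Taylor polynomial of $\lambda_*$.

If $y$ is periodic, it suffices to assume \eqref{HF}, and \emph{(D1)} on the dual lattice. For small $\|v_0\|_s$, one then has $\|v(t)\|_s+\|\psi(t)-\psi_\infty\|_{H^s}\le Ce^{-\theta t}\|v_0\|_s$ for a constant $\psi_\infty$.
\end{theorem}

\begin{proof}
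We first lift the boundary source in \eqref{pert}. Let $\mathsf Rg=\chi(x)\mathbf 1_{x>0}A_1(0^+)^{-1}g$, with $\chi\in C_c^\infty$ and $\chi(0)=1$. Then $u^\sharp=u+\mathsf Rg$ satisfies
\[
\mathcal Lu^\sharp=N^\sharp:=N+\mathcal L\mathsf Rg,\qquad\mathcal B(u^\sharp,\psi)=0 .
\]
The source is quadratic and does not involve $\psi$ itself. By \eqref{slave},
\[
\sup_\eta\|\hat N^\sharp(t,\eta)\|_0\le\|\alpha N^\sharp(t)\|_{L^1_yL^2_x}\le C\|v(t)\|_s^2 .
\]
Let $\mathsf P$ be the projection onto $|\eta|\le\eta_0$. Since $v=u^\sharp+\psi\bar w'-\mathsf Rg$, Duhamel's formula and Lemma \ref{semigroup} give
\[
\|\mathsf Pv(t)\|_0\le C_{\eta_0}\Big(E_0(1+t)^{-\frac{d+1}4}+\|v(t)\|_s^2+\int_0^t(1+t-t')^{-\frac{d+1}4}\|v(t')\|_s^2\,dt'\Big).
\]
The remaining frequencies satisfy $\|(1-\mathsf P)v\|_0\le\eta_0^{-1}\|v\|_s$.

Put $\Xi(t)=\sup_{t'\le t}(1+t')^{(d+1)/4}\|v(t')\|_s$. Since $(d+1)/2>1$, these bounds and \eqref{damp} give
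\[
\Xi\le C\eta_0^{-1}\Xi+C_{\eta_0}(E_0+\Xi^2)
\]
as long as $\Xi\le\eps$, with $C$ independent of $\eta_0$. Take $\eta_0=2C$. By continuity $\Xi\le CE_0$, and the solution is global by Proposition \ref{short}(ii). The bounds on $\nabla\psi$ and $(1-\mathsf P)\psi$ follow from \eqref{slave}. The bound on $\mathsf P\psi$ follows from Duhamel's formula.

For the asymptotics, the remainder in \eqref{decomp} and the times $t'\ge t/2$ contribute $o(t^{-(d-1)/4})$. In what is left, set $\eta=\eta'/\sqrt t$ and use dominated convergence. The constant $M$ is the $\psi$-component of
$\cP_0\big((\hat u^\sharp,\hat\psi)|_{t=0}+\int_0^\infty(\hat N^\sharp,0)\,dt\big)$ at $\eta=0$.

In the periodic case $\mathsf P$ retains finitely many frequencies, and the kernel $(1+t)^{-(d+1)/4}$ becomes $e^{-\theta t}$. The same argument applies with a small exponential weight in $\Xi$. Then $\psi$ converges by \eqref{slave}.
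\end{proof}

When $M\ne0$, the frequencies $|\eta|\sim t^{-1/2}$ show that both algebraic rates are attained.

\subsection{Removing the weight}
We now consider relaxation systems with scalar equilibrium equation, as in \cite{KwZ}. Put $L_\pm(\xi,\eta)=dr(w_\pm)-iA(w_\pm,\xi,\eta)$, and assume:

\smallskip
\noindent{\bf(E)} The first component of $r$ vanishes. For real $(\xi,\eta)$, the spectrum of $L_\pm$ lies in $\Re\lambda<0$, except for a simple eigenvalue $0$ at the origin. Its continuation satisfies $\Re\lambda_\pm\le-\theta(\xi^2+|\eta|^2)$ near the origin, and $\p_\xi\lambda_\pm(0)\ne0$.

\begin{theorem}\label{unweighted}
Assume the hypotheses of Theorem \ref{weighted} for some weight $\alpha$. Assume also \emph{(E)}, and \eqref{HF} for the weight $1$. For data admissible for the weight $1$, with $E_0=\|v_0\|_{H^s\cap W^{2,1}}+\|\psi_0\|_{L^1}$ small, the solution exists globally, and
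\[
\|v(t)\|_{H^s}\le CE_0(1+t)^{-\frac d4},\qquad\|\psi(t)\|_{L^\infty}\le CE_0(1+t)^{-\frac{d-1}4}.
\]
\end{theorem}

\begin{proof}
Let $\chi_\pm(x)$ be smooth, equal to $0$ for $\pm x\le1$ and to $1$ for $\pm x\ge2$. Let $u_\pm$ solve the equation linearized about $w_\pm$ on all of $\R^d$, with data $\chi_\pm v_0$ and source $\chi_\pm Q_0+\sum_{j=1}^d\p_j(\chi_\pm Q_j)$. Put
\[
u^\sharp=u+\mathsf Rg-\chi_+u_+-\chi_-u_- .
\]
Then $\mathcal B(u^\sharp,\psi)=0$. For $|\eta|\le\eta_0$, the transformed data of $(u^\sharp,\psi)$ are $O(E_0)$ in $L^2_\alpha\times\C$. By (A2), the transformed source is bounded in $L^2_\alpha$ by
\[
C\|v\|_{H^s}^2+Cj(u_+)+Cj(u_-),\qquad j(z):=\|e^{-\theta|x|}(\hat z,\p_x\hat z)\|_{L^2_x}.
\]
Thus Lemma \ref{semigroup} applies to $(u^\sharp,\psi)$.

By Duhamel's formula, $u_\pm$ is a superposition of free solutions $z$ of two kinds. The first comes from the data; we normalize $E_0=1$ and set $\Gamma(t)=(1+t)^{1/4}$. The second comes from the source at one time; we normalize $\|v\|_{H^s}=1$ and set $\Gamma(t)=\log(2+t)$. We claim that for $|\eta|\le\eta_0$ and small $\theta'$,
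\begin{equation}\label{far}
\|\hat z(t)\|_{H^1_x}\le C(1+t)^{-1/2}\Gamma(t)e^{-\theta'|\eta|^2t},\qquad
\int_0^te^{\theta'|\eta|^2t'}j(z)\,dt'\le C\Gamma(t).
\end{equation}

In both cases $\hat z(0)$ is bounded in $H^1_x$. By (E), and by (R1) and block diagonalization at large $\xi$, the solution decays exponentially apart from a slow part $\int_{-\delta}^\delta e^{i\xi x+t\lambda_\pm}\phi(\xi)\,d\xi$, present for $|\eta|\le\delta$. For the first kind, $\phi$ is bounded. For the second, $\phi/|(\xi,\eta)|$ is bounded in $L^2$, because the slow projector at the origin annihilates $Q_0$. This gives the first bound.

For the second bound, note that the curve $\xi\mapsto-\lambda_\pm-\theta'|\eta|^2$ lies in the right half-plane, and that its imaginary part has derivative bounded away from zero. The image of $d\xi$ is thus a Carleson measure. The dual of Carleson's embedding theorem \cite[Ch.~II]{Gar} gives
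\[
\sup_x\int_0^\infty e^{2\theta'|\eta|^2t}\Big|\int_{-\delta}^\delta e^{i\xi x+t\lambda_\pm}\phi\,d\xi\Big|^2dt\le C\|\phi\|_{L^2}^2 .
\]
Apply this from a time $T\ge1$, and use the Cauchy--Schwarz inequality. The integral over $[T,2T]$ in \eqref{far} is then at most $C\sqrt T\,\|e^{-c(\xi^2+|\eta|^2)T}\phi\|_{L^2}$. This is $O(T^{1/4})$ for the first kind and $O(1)$ for the second. Dyadic summation proves \eqref{far}.

By \eqref{far} and Lemma \ref{semigroup}, each $z$ contributes at most $C\Gamma(t)e^{-c|\eta|^2t}$ to $\hat\psi$, and $(1+t)^{-1/2}$ times as much to $\hat v$. Hence
\[
\|\mathsf Pv(t)\|_{L^2}\le C_{\eta_0}\Big(E_0(1+t)^{-\frac d4}+\|v(t)\|_{H^s}^2+\int_0^t\frac{\log(2+t-t')}{(1+t-t')^{\frac{d+1}4}}\|v(t')\|_{H^s}^2\,dt'\Big).
\]
If $\|v\|_{H^s}\le\Xi(1+t)^{-d/4}$, the integral is at most $C\Xi^2(1+t)^{-d/4}$ for all $d\ge2$. We close the iteration as before, using \eqref{damp} with weight $1$. Integrating the bound for $\hat\psi$ over $|\eta|\le\eta_0$, and using \eqref{slave} for $|\eta|\geq\eta_0$, gives the bound on $\psi$.
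\end{proof}

\section{Applications: hydraulic shocks}

\subsection{Profiles and statement}
Consider the Saint-Venant equations for inclined flow with Froude number $F$. In this section $g=F^{-2}$, and $c$ is the speed of the wave. We use the frame of the wave, with $x$ pointing uphill. The height $h$ and relative velocity $\mathbf u$ satisfy
\[
h_t+\nabla\cdot(h\mathbf u)=0,\qquad
(h\mathbf u)_t+\nabla\cdot(h\mathbf u\otimes\mathbf u)+\tfrac g2\nabla h^2=-h\mathbf e_1+|c\mathbf e_1-\mathbf u|(c\mathbf e_1-\mathbf u).
\]
Normalize the limiting heights to $H_-=\nu^{-2}$ and $H_+=1$, where $\nu>1$. Put $q=1/(\nu(\nu+1))<\frac12$, so that $c=1+q$. By \cite[Prop.~2.1]{FRYZ}, discontinuous profiles $h=H$, $\mathbf u=(W,0)$ exist for $(\nu+1)/\nu^2<F<\nu(\nu+1)$. They satisfy $W=q/H$ and are constant for $x<0$. For $x>0$, $H$ runs monotonically from $H_*$ to $1$, with
\begin{equation}\label{profile}
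\Delta H'=U^2-H,\qquad U=c-W,\qquad\Delta=gH-W^2>0,\qquad2q^2=gH_*H_-(H_*+H_-).
\end{equation}
Define
\[
F_R(\nu)=\frac{(\nu+1)\sqrt{2(\nu^2+1)}}{2\nu}>2,\qquad F_{2d}(\nu)=\frac{\nu(\nu+1)}{\sqrt{\nu^2+\nu-1}}>F_R(\nu).
\]
The profile is monotone for $F<F_R$, piecewise constant for $F=F_R$, and nonmonotone ($H_*>1$) for $F>F_R$. For $F>F_{2d}$ it is convectively unstable \cite{YZ2}.

\begin{theorem}\label{sv}
Let $\nu>1$ and $(\nu+1)/\nu^2<F<F_{2d}(\nu)$. Take $\kappa_+=F^2(\frac12-q)$ and $\kappa_-$ large.
\begin{enumerate}
\item[(a)] Conditions \emph{(A1)--(A3)} and \eqref{HF} hold, and hence so does \eqref{damp}. If $F<2$, they also hold for the weight $1$, and \emph{(E)} holds.
\item[(b)] Suppose that $L_\eta$ has no eigenvalue in $\Re\lambda\ge0$ for real $\eta\ne0$. Then the shock is nonlinearly stable in the plane in the sense of Theorem \ref{weighted}. If $F<2$, it is also stable in the sense of Theorem \ref{unweighted}.
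\item[(c)] The hypothesis of \emph{(b)} holds for all $(F,\nu)$ in an open neighborhood of the curve $F=F_R(\nu)$, $\nu>1$.
\item[(d)] For every $(F,\nu)$ there is $L_0>0$ such that the shock is exponentially stable, up to translation, under perturbations of any period $2L<2L_0$ in $y$.
\end{enumerate}
\end{theorem}

By reflection, (d) covers a channel of width $L$ with impermeable walls, for data whose reflection is smooth.

\subsection{The ray condition}

\begin{lemma}\label{theta}
$\Theta:=gH+W^2-UW>0$ on $[0^+,+\infty]$.
\end{lemma}

\begin{proof}
We have $H^2\Theta=gH^3-cqH+2q^2$. At $H=1$ this equals $g-q(1-q)$, which is positive exactly when $F<F_{2d}$. For $H\ge1$ its derivative exceeds $q(2-4q)>0$. This covers $H_*\ge1$.

If $H_*\le H\le H_+$, rescale so that $H_-=1$. Then $q=\nu^2/(\nu+1)$, $c=1+q$, and $H=t^2$ with $1<t\le\nu$. We have $q\ge t^2/(t+1)$, and \eqref{profile} gives $g\ge2q^2/(H(H+1))$. Hence
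\[
\frac{H^2\Theta}q\ge q\,\frac{H^2+H+2}{H+1}-H\ge\frac{t^2(t-1)(t^3-1)}{(t+1)(t^2+1)}>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sv}(a), apart from \emph{(E)}]
With $k=U/H$, the linearized equations are
\begin{equation}\label{svlin}
\begin{gathered}
h_t+(Wh+Hu_1)_x+H\p_yu_2=0,\\
\p_tu_1+(Wu_1+gh)_x=-2ku_1-k^2h,\qquad\p_tu_2+W\p_xu_2+gh_y=-ku_2 .
\end{gathered}
\end{equation}
The energy density is $gh^2+H|u|^2$. The sheets are $W\xi$ and $W\xi\pm c_s|(\xi,\eta)|$, where $c_s^2=gH$. So (A1) holds. The profile converges at the rate $(1-2q)/(g-q^2)>\kappa_+$, so (A2) holds.

At an acoustic root put $\omega=\tau+W\xi$, so that $\omega^2=c_s^2(\xi^2+\eta^2)$. In the variables $(h,u)$ at $0^+$,
\[
\ell=(\omega,-H\xi,-H\eta),\qquad b=[H]\big(\tau,\,-W\tau/H,\,\bar c^2\eta/H\big)^T,\qquad\bar c^2=\tfrac g2(H_*+H_-).
\]
Therefore
\begin{equation}\label{lop}
\ell\,b=[H]\,\Delta\,(\xi^2+\varkappa\eta^2),\qquad\varkappa=\frac{gH_*-\bar c^2}{\Delta}=\frac{H_*}{2H_*+H_-}\in(0,\tfrac12).
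\end{equation}
If this vanishes with $\Im\xi\le0$ and $\zeta\neq0$, then $\Im\xi<0$ and $\omega$ is real, so $\Im\tau>0$. By compactness, (A3) holds.

For large $\kappa_-$ we have $\Re PE>0$ on $x<0$, which gives (R1) at $-\infty$. For $x>0$, the unweighted energy identity for \eqref{svlin} has right side
\[
-W'(gh^2+2Hu_1^2)-4kHu_1^2-2k^2Hhu_1-2kHu_2^2 .
\]
The weight adds $2\kappa_+\dot x$ to the growth rate. On the sheet $W\xi$ we have $h=0$, and rays move to $+\infty$ with speed bounded below. There $\gamma\le-2+2\kappa_+q<-1$. The coefficient of reflection into this sheet is bounded, by (A3). So it remains to treat acoustic rays.

By the symmetry $(\xi,\zeta)\mapsto-(\xi,\zeta)$, we may take $a=W\xi-\omega$ with $\omega=c_s|(\xi,\eta)|$ and $\tau>0$. Put $z=\xi/|(\xi,\eta)|$. Then $\dot x=W-c_sz$ and $\dot\omega/\omega=-W'(\frac12+z^2)$. The eigenvector has $gh^2=H|u|^2=\frac12$ and $Hu_1=-c_szh$. For any function $\kappa(x)$, it follows that
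\[
\gamma=\frac{\dot\omega}\omega+2(\kappa_+-\kappa)\dot x-\mathsf d_\kappa,\qquad
\mathsf d_\kappa=k(1+z^2)-\frac{kUz}{c_s}-2\kappa(W-c_sz).
\]
Choose $\kappa=k(U-2W)/(2gH)$, which tends exponentially to $\kappa_+$. The middle term then has bounded integral along broken rays. By Lemma \ref{theta},
\[
\mathsf d_\kappa=k\Big(\Big(z-\frac W{c_s}\Big)^2+\frac\Theta{gH}\Big)\ge\theta>0 .
\]
The first term says that the natural quantity is the wave action, energy divided by $\omega$ \cite{BG}.

We check that reflection does not increase the action. The two acoustic roots at $0^+$ have sum $2W\tau/\Delta>0$, and $\omega\dot x=W\tau-\Delta\xi$ takes opposite values at them. Thus $|\xi_+|<|\xi_-|$. By \eqref{m} and \eqref{lop},
\[
R\,\frac{\omega_-}{\omega_+}=\frac{\Psi(\xi_+^2)}{\Psi(\xi_-^2)}\le1,\qquad\Psi(\xi^2)=\frac{(\xi^2+\varkappa\eta^2)^2}{\xi^2+\eta^2},
\]
because $\Psi$ is increasing. Since $\omega$ is comparable to $|\zeta|$, this proves (R2), and (R1) at $+\infty$. Theorem \ref{equiv} gives \eqref{HF}.

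Now let $F<2$ and $\kappa_\pm=0$. At both endstates $\mathsf d_0=k(1+z^2-Fz)>0$, which gives (R1). Since $\mathsf d_\kappa$ is affine in $\kappa$, it stays positive if we cut off the function $\kappa$ at large $x$. The same argument then gives (R2).
\end{proof}

\subsection{Bounded frequencies}

\begin{proof}[End of the proof of Theorem \ref{sv}]
\emph{Essential spectrum.} At $+\infty$ we have $H=U=k=1$ and $W=q$. For modes $e^{\lambda t+zx+i\eta y}$, put $\Lambda=\lambda+qz+1$. The determinant of \eqref{svlin} is $\Lambda\mathcal Q$, where
\[
\mathcal Q=\Lambda^2-1-gz^2-z+g\eta^2(1+1/\Lambda).
\]
For $z=-\kappa+i\xi$ and $\Lambda=\Lambda_1+i\Lambda_2$, one computes
\begin{multline*}
\Re\mathcal Q+\Lambda_2\Im\mathcal Q=g\xi^2-(1-2g\kappa)\xi\Lambda_2+(2\Lambda_1-1)\Lambda_2^2\\
+(\Lambda_1^2-1+\kappa-g\kappa^2)+g\eta^2\frac{\Lambda_1^2+\Lambda_1}{|\Lambda|^2}.
\end{multline*}
Let $\Re\lambda\ge0$ and $\kappa=\kappa_+$. Then $1-2g\kappa=2q$ and $\Lambda_1\ge1-q\kappa>\frac12$. The quadratic form is positive definite, since $g(2\Lambda_1-1)-q^2\ge\Theta(+\infty)$. The constant term is at least $(g+q^2)\kappa^2>0$. So no root lies on $\Re z=-\kappa_+$. As for large $\lambda$, exactly one lies to its right.

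On $x<0$, the inequality $\Re PE>0$ excludes both neutral and decaying modes. Hence $(\mathcal L_{\lambda,\eta},\mathcal B_{\lambda,\eta})$ is Fredholm for $\Re\lambda\ge0$. Its index is zero, since it is invertible for large $\lambda$. The spectrum in this half-plane thus consists of isolated eigenvalues.

For $F<2$, the same identity with $\kappa=0$ shows that $\mathcal Q\ne0$ for $\Re\lambda\geq0$, except at $\lambda=\xi=\eta=0$. Near that point,
\[
\lambda_+=i(\tfrac12-q)\xi-\tfrac12(g-\tfrac14)\xi^2-g\eta^2+O(|\xi|^3+|\eta|^3).
\]
The other endstate is the same after scaling, with $q$ replaced by $\nu^2/(\nu+1)>\frac12$. This proves (E).

\emph{The frequency $\eta=0$.} Here $u_2=0$, and the eigenvalue problem is one-dimensional. Our weight selects the faster decaying of its two modes. By \cite{SYZ,FRYZ}, it has no eigenvalue $\lambda\ne0$ with $\Re\lambda\ge0$ when $F<\sqrt{2\nu(\nu+1)}$, and this bound exceeds $F_{2d}$.

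An eigenfunction is determined by $\psi$, so $\ker L_0$ is one-dimensional. The mass $\mathcal M=\int h\,dx-[H]\psi$ vanishes on the range of $L_0$. It equals $H_--H_+\ne0$ on the translation mode. Hence $0$ is algebraically simple.

\emph{Condition \emph{(D2)}.} Normalize the eigenfunction of $\lambda_*(\eta)$ by $\psi=1$, and write $u_2=i\eta\phi$. Integrating the mass equation gives $\lambda_*\mathcal M=\eta^2\int_0^\infty H\phi$. As $\eta\to0$ we have $h\to-H'$, and $\phi$ tends to the solution of
\[
W\phi_0'+k\phi_0=gH',\qquad q\phi_0(0)=\tfrac g2[H^2].
\]
Let $Y>0$ be the bounded solution of $kY-WY'=1$. Integration by parts gives $\lambda_*=-\beta\eta^2+O(|\eta|^3)$, where
\[
(H_+-H_-)\beta=\int_0^\infty H\phi_0\,dx=\tfrac g2Y(0)[H^2]+g\int_0^\infty YHH'\,dx .
\]
This is positive if $H'\ge0$. If $H'<0$, then $H>1$ and $k=(cH-q)/H^2$ increases with $x$. So $Y\le1/k$ and $Y'\le0$, and the right side is at least $\frac g2Y(0)(H_+^2-H_-^2)>0$.

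This proves (D2), and with it (b). For (d), condition \eqref{HF} excludes eigenvalues in $\Re\lambda\ge0$ for large $|\eta|$. When $L$ is small, this covers all nonzero lattice frequencies.

\emph{Proof of \emph{(c)}.} Let $F=F_R$, so that the coefficients are constant and $[r]=0$. Suppose that $\lambda$ is an eigenvalue with $\Re\lambda\ge0$ and $\eta\ne0$. Let $z$ be the root with $\Re z>-\kappa_+$; then $\Re\Lambda>0$. Its left null vector $(1,-z/(\Lambda+1),-i\eta/\Lambda)$ must annihilate $(\lambda,-q\lambda,i\bar c^2\eta)^T$. That is,
\begin{equation}\label{riem}
\lambda\,\Lambda\,\frac{\Lambda+1+qz}{\Lambda+1}=-\bar c^2\eta^2 .
\end{equation}
Now $\Lambda^2-1=\lambda(\Lambda+1+qz)+q^2z^2+2qz$. So \eqref{riem} and $\mathcal Q=0$ give
\[
(z+z_0)^2=z_0^2+\varkappa\eta^2(1+1/\Lambda),\qquad z_0=(\tfrac12-q)/\Delta>\kappa_+ .
\]
By conjugation we may assume $\Im\Lambda\ge0$. Since $\Re(z+z_0)>0$, the last equation implies $\Re z>0$ and $\Im z\le0$. Hence $\Im\lambda\ge0$. The three factors on the left of \eqref{riem} then have arguments in $[0,\frac\pi2]$, $[0,\frac\pi2)$ and $(-\pi,0]$. Their product cannot be negative, a contradiction.

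It remains to see that the hypothesis of (b) is open in $(F,\nu)$. The weighted coefficients vary continuously in $C^1(I)$. The formulas of Proposition \ref{construct}, with the same polynomials and the same $Q$, therefore give a symmetrizer for nearby parameters. So \eqref{HF} holds with locally uniform constants. Near $(\lambda,\eta)=0$ the only eigenvalue is $\lambda_*(\eta)$, whose expansion is locally uniform. On the remaining compact set, invertibility persists under perturbation.
\end{proof}

\section{Discussion and open problems}

For an extreme subshock, Theorem \ref{equiv} shows that nonlinear damping requires nothing beyond the linear high-frequency bound. The reason is Lemma \ref{roots}. At each frequency at most one mode reaches the subshock from behind, so at most one loop of rays passes through it, and reflected waves cannot interfere.

\subsection{Open problems}
For intermediate subshocks, or for several subshocks, there may be several loops at one frequency. We do not know whether \eqref{HF} then implies \eqref{damp}.

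When the equilibrium equations form a system, as in relaxing gas flow, Theorem \ref{equiv} still applies with $\alpha\equiv1$. However, outgoing equilibrium waves prevent the spectral gap used in Lemma \ref{semigroup}. What is missing in that case is a low-frequency analysis of the front, along the lines of \cite{Kw}.

For hydraulic shocks, it remains to prove the hypothesis of Theorem \ref{sv}(b) away from the curve $F=F_R$, and in particular for $F<2$. Our estimates confine any unstable eigenvalue to a compact set of frequencies with $\eta\ne0$, so a computer-assisted version of \cite{YZ2} would settle the question for given parameters.

\end{document}
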